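\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\so}{\mathfrak{so}(3,1)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Deformations of Arithmetic Hyperbolic 3-Manifolds Without Bending}
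\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed arithmetic hyperbolic 3-manifold with an amphicheiral finite cover has finite covers whose spaces of convex projective structures have dimension growing linearly with the volume. This applies to infinitely many commensurability classes that contain no totally geodesic surface. The same count of obstructions integrates Scannell's conformal deformations of the odd Fibonacci manifolds and proves a conjecture of Choi, Porti and Yoon on Turk's head knots.
\end{abstract}

\section{Introduction}

The rigidity theorems of Calabi, Weil and Mostow leave no room to deform the fundamental group of a closed orientable hyperbolic 3-manifold $M$ inside $\SO_0(3,1)$. There may be room in a larger group $G$. Small deformations in $\SL_4(\R)$ give convex projective structures on $M$, and those in $\SO_0(4,1)$ give flat conformal structures. We write $d_G(M)$ for the dimension of the space of conjugacy classes of representations near the hyperbolic one, and $d(M)$ when $G=\SL_4(\R)$. We say that $M$ \emph{flexes} if $d(M)>0$.

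The classical source of deformations is bending. Johnson and Millson \cite{JM} proved that $r$ disjoint, embedded, two-sided totally geodesic surfaces give $d(M)\geq r$. As a consequence, arithmetic manifolds of simplest type have finite covers for which $d$ is arbitrarily large. In dimension 3 these are exactly the arithmetic manifolds that contain an immersed closed totally geodesic surface.

Far less is known in the absence of such surfaces. Cooper, Long and Thistlethwaite \cite{CLT06,CLT07} found by computer that about one percent of 4500 small manifolds flex, and described the resulting set as mysterious. Heusener and Porti \cite{HP} found one-parameter deformations of orbifold fillings of the figure-eight knot. Ballas \cite{Ballas} extended these to amphicheiral knots satisfying two rigidity hypotheses. The problem of finding the topological causes of flexibility was recently posed again by Monroe \cite{Monroe}, who obtains lower bounds on infinitesimal deformations from piecewise totally geodesic complexes. To our knowledge, none of this work decides the following basic case of that problem.

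\begin{question}\label{q:main}
Can $d(M)$ be arbitrarily large when $M$ contains no immersed closed totally geodesic surface? In particular, does the conclusion of Johnson and Millson hold for any arithmetic manifold that is not of simplest type?
\end{question}

We answer both parts affirmatively. An orientable manifold is \emph{amphicheiral} if it has an orientation-reversing self-homeomorphism.

\begin{theorem}\label{thm:arith}
Let $M$ be a closed orientable arithmetic hyperbolic 3-manifold with an amphicheiral finite cover. Then there are $c>0$ and finite covers $M_n$ of $M$ with $\vol(M_n)\to\infty$ and
\[
d(M_n)\geq c\,\vol(M_n).
\]
The hypothesis holds for infinitely many commensurability classes in which no manifold contains an immersed closed totally geodesic surface.
\end{theorem}

Linear growth is the fastest possible, since the rank of the fundamental group grows at most linearly with the degree of a cover. The theorem rests on a lower bound that involves only the action of a symmetry on ordinary homology.

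\begin{theorem}\label{thm:lef}
Let $M$ be a closed orientable hyperbolic 3-manifold and $\phi$ an orientation-reversing isometry whose order is a power of $2$. Let $t$ be the trace of $\phi$ on $H_1(M;\Q)$. Then
\[
d(M)\geq |1-t|.
\]
If $\phi$ is an involution, then $d(M)\geq 3|1-t|$ and $d_{\SO_0(4,1)}(M)\geq 2|1-t|$. In particular, every amphicheiral closed hyperbolic 3-manifold with even first Betti number flexes.
\end{theorem}

The bounds for $d(M)$ in both theorems also hold for $G=\SU(3,1)$.

The starting point is the idea of Heusener--Porti and Ballas. If a symmetry acts by $+1$ on the twisted first cohomology and by $-1$ on the second, then all obstructions to integrating a deformation vanish. The rigidity hypotheses in \cite{Ballas} serve to arrange these signs. We allow both signs to occur in both degrees. Some obstructions then survive, but a Lefschetz number shows that on one eigenspace there are fewer equations than unknowns. Projective duality makes these equations odd, so the Borsuk--Ulam theorem supplies real solutions.

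Lefschetz numbers have long been used to produce cohomology of arithmetic groups; see Rohlfs \cite{Rohlfs}. Related dimension counts were made for reflection groups by Kapovich \cite{Kap} and Choi--Lee \cite{CL}, and by means of twisted Euler characteristics by Porti \cite{Porti}.

We give two further applications. The Fibonacci manifold $F_n$ is the $n$-fold cyclic branched cover of the figure-eight knot, and is hyperbolic for $n\geq4$. Scannell \cite{Sc} constructed infinitesimal conformal deformations of these manifolds. We integrate them when $n$ is odd.

\begin{theorem}\label{thm:fib}
For odd $n\geq5$, the space $H^1(F_n,\mathfrak{so}(4,1))$ is two-dimensional, and each of its elements is tangent to a smooth path of representations into $\SO_0(4,1)$.
\end{theorem}

A knot is \emph{strongly positive amphicheiral} if it can be placed in $\R^3\setminus\{0\}$ so as to be invariant under $x\mapsto -x$. Choi, Porti and Yoon \cite{CPY} showed that symmetries of this kind produce large character varieties, provided that a suitable irreducible representation exists. They conjectured that the conclusion holds for all Turk's head knots $Th(p,q)$ with $p$ and $q$ odd. We prove more.

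\begin{theorem}\label{thm:knot}
The $\SL_2(\C)$ character variety of a strongly positive amphicheiral knot with non-trivial Alexander polynomial has a component of dimension at least $2$. This applies to $Th(p,q)$ for all coprime odd $p,q\geq3$.
\end{theorem}

Our method does not treat the conformal deformations of $F_n$ for even $n$, and it leaves the following open.

\begin{question}
Does some closed arithmetic hyperbolic 3-manifold flex without having an amphicheiral finite cover?
\end{question}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:obs} counts obstructions and proves Theorem \ref{thm:lef}. Section \ref{sec:arith} constructs symmetries of arithmetic manifolds and proves Theorem \ref{thm:arith}. Theorems \ref{thm:fib} and \ref{thm:knot} are proved in Section \ref{sec:examples}.

\section{Representations and Geometric Structures}\label{sec:prelim}

Let $J=\diag(1,1,1,-1)$, and identify $\Isom(\HH^3)$ with the group $\mathrm{O}^+(3,1)$ that preserves $J$ and the upper sheet of the hyperboloid. Let $M=\HH^3/\Gamma$ be closed and orientable, so that $\Gamma\subset\SO_0(3,1)$.

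The letter $G$ denotes one of $\SL_4(\R)$, $\SU(3,1)$ and $\SO_0(4,1)$. In the last case the form is $J\oplus(1)$, and $\mathrm{O}^+(3,1)$ occupies the upper left block. Write $\rho_0:\Gamma\to G$ for the inclusion. A choice of $r$ generators of $\Gamma$ identifies $\Hom(\Gamma,G)$ with a real algebraic subset of $G^r$.

We define $d_G(M)$ to be the largest $d$ such that every neighborhood of $\rho_0$ in $\Hom(\Gamma,G)$ contains a $d$-dimensional submanifold of $G^r$ whose points are pairwise non-conjugate under $G$. Real algebraic sets are locally path connected, so these representations are joined to $\rho_0$ by short paths. For $G=\SL_4(\R)$, all representations near $\rho_0$ are holonomies of properly convex projective structures on $M$ \cite{Koszul}, and these structures are strictly convex \cite{Benoist}.

Each $G$ has an involution $\sigma$ that commutes with conjugation by $\mathrm{O}^+(3,1)$. For $\SL_4(\R)$ and $\SU(3,1)$ it is $g\mapsto J(g^t)^{-1}J$. For $\SO_0(4,1)$ it is conjugation by $\diag(I_4,-1)$. Its $\pm1$-eigenspaces give a splitting of $\mathrm{O}^+(3,1)$-modules
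\[
\g=\so\oplus\m .
\]
In the first two cases $\m$ is isomorphic to the module $\mathfrak v$ defined by $\mathrm{Sym}^2(\R^{3,1})=\R\oplus\mathfrak v$. In the third case $\m\cong\R^{3,1}$.

We use the same letters for the associated flat bundles over $M$. The normalizer of $\Gamma$ in $\mathrm{O}^+(3,1)$ acts on $\HH^3\times\g$, and so $\Isom(M)$ acts on these bundles and on their cohomology.

\begin{lemma}\label{lem:coh}
We have $H^0(M,\g)=H^3(M,\g)=0$. For $i=1,2$ we have $H^i(M,\g)=H^i(M,\m)$, and $\sigma$ acts on this space as $-1$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is Zariski dense in $\SO_0(3,1)$, so $H^0(M,\g)=0$. Calabi--Weil rigidity gives $H^1(M,\so)=0$ \cite{Weil}. Poincar\'e duality, applied with the Killing form, gives $H^3(M,\g)=0$ and $H^2(M,\so)=0$.
\end{proof}

\section{Counting Obstructions}\label{sec:obs}

\subsection{The obstruction map}

We first collect all the obstructions into one convergent map. The construction is Kuranishi's (see \cite{GM}). We include the proof because we need it over $\R$ and equivariantly.

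\begin{proposition}\label{prop:kur}
There are an invariant ball $B$ about $0$ in $H^1(M,\g)$, a real analytic map $\kappa:B\to H^2(M,\g)$ and a smooth embedding $h:B\to G^r$ with the following properties.
\begin{enumerate}
\item The map $\kappa$ commutes with $\Isom(M)$ and with $\sigma$. In particular it is odd.
\item If $\kappa(x)=0$, then $h(x)\in\Hom(\Gamma,G)$.
\item We have $h(0)=\rho_0$, and the derivative of $h$ at $0$ sends $x$ to a cocycle representing $\pm x$.
\item Distinct points of $B$ have non-conjugate images under $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
A point of $\HH^3$ determines a positive definite form on $\R^{3,1}$, obtained by reversing the sign on the corresponding line. The resulting Hilbert--Schmidt norm on $\g$ defines a bundle metric invariant under $\Isom(M)$ and $\sigma$. Let $P$ be the projection onto harmonic $\g$-valued forms and $\mathsf G$ the Green operator. We identify cohomology with harmonic forms.

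On the Sobolev space $W^4$ of $\g$-valued 1-forms, consider the continuous polynomial map
\[
\Phi(a)=a+\tfrac12 d^*\mathsf G[a,a].
\]
It is equivariant, and its derivative at $0$ is the identity. It therefore has an equivariant analytic inverse near $0$. For small harmonic $x$, put $a(x)=\Phi^{-1}(x)$ and $\kappa(x)=P[a(x),a(x)]$. Then (1) holds, and oddness follows from Lemma \ref{lem:coh}.

Let $a=a(x)$ and $R=da+\frac12[a,a]$. Since $dx=0$, we have $da=-\frac12dd^*\mathsf G[a,a]$. The Hodge decomposition and the identity $[[a,a],a]=0$ give
\[
R=\tfrac12\kappa(x)+\tfrac12d^*\mathsf G\,d[a,a]=\tfrac12\kappa(x)+d^*\mathsf G[R,a].
\]
If $\kappa(x)=0$, then $\|R\|_{W^3}\leq C\|R\|_{W^3}\|a\|_{W^4}$, and so $R=0$ when $x$ is small.

Add $a(x)$ to the flat $G$-connection defined by $\rho_0$. Let $h(x)\in G^r$ be the holonomy of the sum along fixed loops representing the generators. This depends smoothly on $x$, because $W^4\subset C^2$. The connection has curvature $R$, which gives (2). The derivative of $a(x)$ at $0$ is the inclusion of the harmonic forms, so (3) is the de Rham isomorphism.

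By (3) and the vanishing of $H^0(M,\g)$, the map $\Psi(g,x)=g\,h(x)g^{-1}$ is an immersion at $(1,0)$. It is therefore an embedding near that point. If (4) fails on every ball, then there are $x_j\neq y_j$ tending to $0$ and $g_j\in G$ with $\Psi(g_j,x_j)=\Psi(1,y_j)$. After passing to a subsequence, $g_j/\|g_j\|$ converges to a non-zero matrix $T$ that commutes with $\rho_0(\Gamma)$.

For $\SL_4(\R)$ and $\SU(3,1)$, the matrix $T$ is scalar. Since $\det g_j=1$, the sequence $g_j$ is bounded, and a subsequence converges to a central element. For $\SO_0(4,1)$, we have $T=\diag(\alpha I_4,\beta)$. Writing $J'=J\oplus(1)$, we get $\lim J'/\|g_j\|^2=T^tJ'T\neq0$. Again $g_j$ is bounded, and a subsequence converges to $\diag(\pm I_4,\pm1)$. The only such element of $\SO_0(4,1)$ is the identity.

In every case we may multiply by a central element and assume that $g_j\to1$. This contradicts the injectivity of $\Psi$ near $(1,0)$.
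\end{proof}

\subsection{Odd equations}

A real system with more unknowns than equations can have an isolated solution. This cannot happen at the origin of an odd system.

\begin{lemma}\label{lem:bu}
Let $p>q$, and let $\kappa$ be an odd real analytic map from a ball about $0$ in $\R^p$ to $\R^q$. Then $Z=\kappa^{-1}(0)$ contains a submanifold of dimension $p-q$.
\end{lemma}

\begin{proof}
The analytic set $Z$ is a countable union of submanifolds. Suppose that they all have dimension less than $p-q$. By Sard's theorem, some sphere $S$ centered at $0$ is transverse to all of them. Then $Z\cap S$ is a countable union of manifolds of dimension at most $p-q-2$.

Let $S^q\subset S$ be a great sphere. For almost every $g\in\mathrm O(p)$, the sphere $gS^q$ is transverse in $S$ to all these manifolds. Since $q+(p-q-2)<p-1$, it misses $Z$. But the Borsuk--Ulam theorem says that the odd map $\kappa:gS^q\to\R^q$ has a zero.
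\end{proof}

Given an isometry $\phi$ and a sign $\epsilon=\pm1$, let $H^i_\epsilon$ be the $\epsilon$-eigenspace of $\phi$ on $H^i(M,\m)$.

\begin{corollary}\label{cor:index}
For either sign, $\kappa(B\cap H^1_\epsilon)\subset H^2_\epsilon$ and
\[
d_G(M)\geq\dim H^1_\epsilon-\dim H^2_\epsilon .
\]
\end{corollary}

\begin{proof}
If $\phi x=\epsilon x$, then $\phi\kappa(x)=\kappa(\epsilon x)=\epsilon\kappa(x)$. Apply Lemma \ref{lem:bu} to the restriction of $\kappa$ to arbitrarily small balls in $H^1_\epsilon$, and then apply $h$.
\end{proof}

\subsection{Lefschetz numbers}

Let $f$ be a diffeomorphism of finite order of a compact manifold, acting on a flat vector bundle $W$. Let $L(f,W)$ be the alternating sum of its traces on cohomology with coefficients in $W$. Then
\begin{equation}\label{eq:lef}
L(f,W)=\sum_{C}\chi(C)\,\tr(f|W_C),
\end{equation}
where $C$ runs over the components of $\Fix(f)$ and $W_C$ is the fiber at a point of $C$. To see this, take an invariant triangulation in which every simplex preserved by $f$ is fixed pointwise, and compute the traces on cochains.

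\begin{proposition}\label{prop:index}
Let $\phi$ be an orientation-reversing isometry of $M$ whose order $n$ is a power of $2$. For one of the two signs $\epsilon$, the difference $\dim H^1_\epsilon-\dim H^2_\epsilon$ has the following value.
\begin{enumerate}
\item If $\m=\mathfrak v$ and $n\geq4$, then $\Fix(\phi)$ is finite and the value is $\frac12\chi(\Fix\phi)$.
\item If $\m=\mathfrak v$ and $n=2$, the value is $\frac32|\chi(\Fix\phi)|$.
\item If $\m=\R^{3,1}$ and $n=2$, the value is $N-\chi(\Sigma)$. Here $\Fix(\phi)$ consists of $N$ isolated points and a possibly empty totally geodesic surface $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Even powers of $\phi$ preserve orientation. Their fixed sets are closed manifolds of odd dimension, so their Lefschetz numbers vanish by \eqref{eq:lef}. Since $H^0=H^3=0$, it follows that
\begin{equation}\label{eq:index}
\dim H^1_\epsilon-\dim H^2_\epsilon=-\frac1n\sum_{j=0}^{n-1}\epsilon^jL(\phi^j,\m)=-\frac\epsilon n\sum_{j\text{ odd}}L(\phi^j,\m).
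\end{equation}
We choose $\epsilon$ to make this non-negative.

Each odd power of $\phi$ generates $\langle\phi\rangle$, and so has the same fixed set as $\phi$. At a fixed point, $\phi$ lifts to an element of $\mathrm O^+(3,1)$ of order $n$ with eigenvalues $1,-1,\zeta,\zeta^{-1}$. The traces of this element are
\[
\zeta+\zeta^{-1}\ \text{ on }\R^{3,1},\qquad 1+\zeta^2+\zeta^{-2}\ \text{ on }\mathfrak v .
\]

If $n=2$, then $\zeta=1$ along $\Sigma$ and $\zeta=-1$ at the isolated fixed points. Thus $L(\phi,\mathfrak v)=3\chi(\Fix\phi)$ and $L(\phi,\R^{3,1})=2\chi(\Sigma)-2N$. Since $\chi(\Sigma)\leq0$, this proves (2) and (3).

If $n\geq4$, then $\zeta$ is a primitive $n$th root of unity, and every fixed point is isolated. The sum of $1+\zeta^{2j}+\zeta^{-2j}$ over odd $j$ modulo $n$ is $-n/2$ when $n=4$ and $n/2$ when $n\geq8$. It is the same at every fixed point, so \eqref{eq:index} gives (1).
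\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lef}]
By Poincar\'e duality, the traces of $\phi$ on the rational homology in degrees $0,1,2,3$ are $1,t,-t,-1$. Formula \eqref{eq:lef} with trivial coefficients gives $\chi(\Fix\phi)=2-2t$. Also $N-\chi(\Sigma)\geq|N+\chi(\Sigma)|$. The three inequalities now follow from Corollary \ref{cor:index} and Proposition \ref{prop:index}.

If $M$ is amphicheiral, then Mostow rigidity provides an orientation-reversing isometry. Some odd power $\phi$ of it has order a power of $2$. The characteristic polynomial of $\phi$ on $H_1(M;\Q)$ is a product of factors $x\pm1$ and $x^{2^j}+1$ with $j\geq1$. Hence $t\equiv b_1(M)\pmod 2$. If $b_1(M)$ is even, then $t\neq1$.
\end{proof}

For branched covers we obtain the conclusion of \cite{Ballas} with no rigidity hypothesis and no restriction on the degree.

\begin{corollary}
Every hyperbolic cyclic branched cover of an amphicheiral knot flexes.
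\end{corollary}

\begin{proof}
The symmetry of the knot lifts to the cover. A generator of the deck group has neither $1$ nor $-1$ as an eigenvalue on $H_1(M;\Q)$, because $S^3$ and the double branched cover are rational homology spheres. Thus $b_1(M)$ is even.
\end{proof}

\section{Arithmetic Manifolds}\label{sec:arith}

Theorem \ref{thm:arith} requires a symmetry with many fixed points. We first find one fixed point using arithmetic, and then multiply it in cyclic covers.

\subsection{A symmetry of order four}

Identify $\SO_0(3,1)$ with $\mathrm{PGL}_2(\C)$. We recall some facts from \cite[Chapters 3 and 8]{MR}. A cocompact arithmetic group $\Gamma$ has an invariant trace field $k\subset\C$ with exactly one complex place, and an invariant quaternion algebra $A\subset M_2(\C)$, which is a division algebra over $k$. The subsets $k$ and $A$ are unchanged when $\Gamma$ is replaced by a commensurable subgroup of $\mathrm{PGL}_2(\C)$. The group $\Gamma$ is commensurable with the image of the norm one elements of any order of $A$. In particular, $A^\times$ commensurates $\Gamma$.

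\begin{proposition}\label{prop:four}
Let $\Gamma$ be cocompact and arithmetic. If its commensurator in $\Isom(\HH^3)$ contains an orientation-reversing element, then it contains one of order $4$.
\end{proposition}

\begin{proof}
Write the given element as $\psi(z)=g(\bar z)$ on the sphere at infinity, with $g\in\mathrm{GL}_2(\C)$. Conjugation by $\psi$ is induced by the ring automorphism $\theta(x)=g\bar xg^{-1}$ of $M_2(\C)$. Since $\psi$ commensurates $\Gamma$, we have $\bar k=k$ and $\theta(A)=A$.

Put $k_0=k\cap\R$ and write $k=k_0(\sqrt\delta)$. Since $k$ has only one complex place, $\delta$ is positive at every real place of $k_0$ other than the inclusion $k_0\subset\R$.

By the Skolem--Noether theorem, $\theta^2$ is conjugation by some $x\in A^\times$. As $\theta$ commutes with $\theta^2$, we have $\theta(x)=\lambda x$ for some $\lambda\in k^\times$. Applying $\theta$ again gives $\lambda\bar\lambda=1$. By Hilbert's Theorem 90, $\lambda=s/\bar s$ for some $s\in k^\times$. Replacing $x$ by $sx$, we may assume that $\theta(x)=x$. The matrix $g\bar g$ also induces $\theta^2$ and is fixed by $\theta$. Hence $x=\mu g\bar g$ with $\mu\in\R^\times$.

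For $y\in A^\times$, the isometry $y\psi$ reverses orientation and commensurates $\Gamma$. Its square is represented by the matrix $y\theta(y)x$. It therefore has order $4$ if
\[
q(y)=\tr\bigl(y\,\theta(y)\,x\bigr)
\]
vanishes. Now $\theta(y\theta(y)x)=\theta(y)xy$, and taking traces shows that $\overline{q(y)}=q(y)$. Thus $q$ is a quadratic form over $k_0$ on the eight-dimensional $k_0$-vector space $A$.

We check that $q$ is isotropic at each real place of $k_0$. At the inclusion we have $A\otimes_{k_0}\R=M_2(\C)$, and $q(y)=\mu\tr(u\bar u)$ with $u=yg$. This takes opposite signs at $u=I$ and at $u=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At any other real place $\delta>0$, and the identity $q(\sqrt\delta\,y)=-\delta\,q(y)$ shows that $q$ is not definite.

A form in at least five variables is isotropic at every finite place. By the Hasse--Minkowski theorem, $q(y)=0$ for some non-zero $y\in A$. This $y$ is invertible, because $A$ is a division algebra.
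\end{proof}

\subsection{Multiplying the fixed points}

The next step does not use arithmeticity. It uses the following consequence of the work of Agol \cite{Agol} and Haglund--Wise \cite{HW}. The group $\Gamma$ has a finite index subgroup $\Gamma_0$ such that every quasiconvex subgroup of $\Gamma_0$ is a retract of a finite index subgroup of $\Gamma_0$. This property passes to finite index subgroups of $\Gamma_0$.

\begin{proposition}\label{prop:covers}
Let $M=\HH^3/\Gamma$ be closed and orientable. Suppose that the commensurator of $\Gamma$ contains an orientation-reversing element $\tau$ of finite order. Then $M$ has a finite cover $M_1$ which has, for every $n$, an $n$-fold cyclic cover $M_n$ with
\[
d(M_n)\geq n/2,\qquad d_{\SU(3,1)}(M_n)\geq n/2 .
\]
If $\tau$ is an involution, then also $d_{\SO_0(4,1)}(M_n)\geq n$.
\end{proposition}

\begin{proof}
Replacing $\tau$ by an odd power, we may assume that its order $\ell$ is a power of $2$. Take $\Gamma_0$ as above and intersect its conjugates by the powers of $\tau$. We may then assume that $\tau$ normalizes $\Gamma_0$.

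If $\ell=2$ we shrink $\Gamma_0$ once more. The entries of the matrices in $\langle\Gamma_0,\tau\rangle\subset\mathrm O^+(3,1)$, together with $1/2$, generate a finitely generated ring. Reduction modulo a maximal ideal maps this ring onto a finite field of odd characteristic. Replace $\Gamma_0$ by the kernel of this reduction. Reflections in planes have trace $2$ and reflections in points have trace $-2$. So all involutions in $\Gamma_0\tau$ are now of the same kind.

The pairs of fixed points of loxodromic elements of $\Gamma_0$ are dense in $S^2\times S^2$. We can therefore choose a loxodromic $\gamma\in\Gamma_0$ such that the $2\ell$ fixed points of the elements $\tau^j\gamma\tau^{-j}$ are distinct. After $\gamma$ is replaced by a large power, these $\ell$ elements freely generate a Schottky group $S$. This group is quasiconvex in $\Gamma_0$ and is normalized by $\tau$.

Choose a finite index subgroup $\Gamma'\subset\Gamma_0$ containing $S$ with a retraction $\pi:\Gamma'\to S$, and put $\Gamma_1=\bigcap_j\tau^j\Gamma'\tau^{-j}$. Then $S\subset\Gamma_1$. Let $e:S\to\Z$ send each free generator to $1$. The homomorphism
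\[
\Gamma_1\to\Z,\qquad g\mapsto\sum_{j=0}^{\ell-1}e\bigl(\pi(\tau^jg\tau^{-j})\bigr)
\]
is invariant under $\tau$ and sends $\gamma$ to $\ell$. Dividing by a suitable integer gives a $\tau$-invariant surjection $\omega:\Gamma_1\to\Z$. Extend it to the discrete group $\Gamma_1\rtimes\langle\tau\rangle$ by setting $\omega(\tau)=0$.

Let $\Gamma_n=\Gamma_1\cap\omega^{-1}(n\Z)$ and $M_n=\HH^3/\Gamma_n$. Then $\tau$ induces an isometry $\phi_n$ of $M_n$ of order $\ell$. The set $\Fix(\phi_1)$ is non-empty, since $\tau$ fixes a point of $\HH^3$. It is either finite or, by our choice of $\Gamma_0$, a closed hyperbolic surface. Hence $\chi(\Fix\phi_1)\neq0$.

Suppose that $p\in\HH^3$ projects into $\Fix(\phi_1)$. Then $g\tau$ fixes $p$ for some $g\in\Gamma_1$. The element $g\tau$ has finite order, so $\omega(g)=\omega(g\tau)=0$ and $g\in\Gamma_n$. Thus $p$ projects into $\Fix(\phi_n)$. It follows that $\Fix(\phi_n)$ is the full preimage of $\Fix(\phi_1)$, and so $|\chi(\Fix\phi_n)|\geq n$. Corollary \ref{cor:index} and Proposition \ref{prop:index} finish the proof.
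\end{proof}

\subsection{Classes without totally geodesic surfaces}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
By Mostow rigidity, an amphicheiral finite cover gives an orientation-reversing element of the commensurator of $\Gamma$. Propositions \ref{prop:four} and \ref{prop:covers} then give the inequality, with $c=1/(2\vol(M_1))$.

For the examples, take distinct primes $p,p'\equiv3\pmod4$. Both are inert in $k=\Q(i)$. Let $A\subset M_2(\C)$ be the quaternion algebra over $k$ ramified exactly at $p$ and $p'$. Let $\Gamma$ be a torsion-free finite index subgroup of the image of the norm one elements of an order of $A$. It is cocompact because $A$ is a division algebra. Different pairs $\{p,p'\}$ give different commensurability classes.

The complex conjugate algebra $\bar A$ has the same ramification as $A$, so the two are isomorphic over $k$. By Skolem--Noether, $g\bar Ag^{-1}=A$ for some $g\in\mathrm{GL}_2(\C)$. The map $x\mapsto g\bar xg^{-1}$ takes orders of $A$ to orders of $A$, so $z\mapsto g(\bar z)$ commensurates $\Gamma$. By Proposition \ref{prop:four}, the commensurator contains an orientation-reversing element of order $4$. This element normalizes a finite index subgroup of any group commensurable with $\Gamma$. Hence every manifold in the class has an amphicheiral finite cover.

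It remains to exclude surfaces, which we do by the standard argument (see \cite[Section 9.5]{MR}). An immersed closed totally geodesic surface in any manifold of the class would give a non-elementary Fuchsian subgroup of $\Gamma$. The traces of its preimage in $A$ lie in $k\cap\R=\Q$. Its $\Q$-span is then a quaternion algebra $A_0$ over $\Q$ with $A=A_0\otimes k$. The completion $k_p$ is a quadratic extension of $\Q_p$, and so it splits every quaternion algebra over $\Q_p$. Thus $A$ is unramified at $p$, a contradiction.
\end{proof}

\section{Two Families of Examples}\label{sec:examples}

\subsection{Fibonacci manifolds}

The fundamental group of $F_n$ is the Fibonacci group $F(2,2n)$, which is generated by two elements \cite{HKM,HLM}. In this subsection $G=\SO_0(4,1)$, so $\m=\R^{3,1}$.

\begin{proof}[Proof of Theorem \ref{thm:fib}]
The figure-eight knot is preserved by an orientation-reversing involution of $S^3$ whose fixed set consists of two points on the knot. This involution reverses the knot, so it acts trivially on the first homology of the complement. Its lifts to $F_n$ therefore commute with the deck group $\Z/n$. Since $n$ is odd, one of the lifts is an involution $\phi$, and it has exactly two fixed points. By \cite{DL}, we may assume that $\Z/n\times\langle\phi\rangle$ acts by isometries.

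Proposition \ref{prop:index} gives a sign $\epsilon$ with $\dim H^1_\epsilon=2+\dim H^2_\epsilon$. Because $\phi$ reverses orientation, Poincar\'e duality gives $\dim H^2_\epsilon=\dim H^1_{-\epsilon}$. Hence
\[
\dim H^1(F_n,\R^{3,1})=2+2\dim H^1_{-\epsilon}.
\]
For a two-generator group the cocycles have dimension at most $8$, while the coboundaries have dimension $4$. So $\dim H^1_{-\epsilon}\leq1$. The group $\Z/n$ has odd order and must act trivially on this real vector space. Thus
\[
H^1_{-\epsilon}\subset H^1(F_n,\R^{3,1})^{\Z/n}=H^1(\Pi,\R^{3,1}),
\]
where $\Pi$ is the orbifold fundamental group of $F_n/(\Z/n)$.

The figure-eight knot is a two-bridge knot, so $\Pi$ is generated by two rotations of order $n$. The value of a cocycle on such a rotation $a$ lies in the two-dimensional image of $a-1$. The cocycles of $\Pi$ therefore have dimension at most $4$, and all of them are coboundaries.

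We conclude that $H^1_{-\epsilon}=0$ and $H^2_\epsilon=0$, and that $H^1(F_n,\g)=H^1_\epsilon$ is two-dimensional. By Corollary \ref{cor:index}, $\kappa$ vanishes identically. Parts (2) and (3) of Proposition \ref{prop:kur} give the required paths.
\end{proof}

\subsection{Strongly positive amphicheiral knots}

Here we count obstructions over $\C$, where oddness is not needed. Let $H=\mathrm{PSL}_2(\C)$, with Lie algebra $\h$. We use the following standard fact (see \cite{FM}).

Let $\Lambda$ be finitely presented and $\rho\in\Hom(\Lambda,H)$. The obstruction to lifting a deformation of $\rho$ along a small extension of Artinian local $\C$-algebras is a class in $H^2(\Lambda,\h)$, and it is natural under restriction to subgroups. Suppose that all these classes lie in a subspace $O$. Then the completed local ring of the scheme $\Hom(\Lambda,H)$ at $\rho$ is a power series ring in $\dim Z^1(\Lambda,\h)$ variables, modulo at most $\dim O$ relations.

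Let $K$ be a knot as in Theorem \ref{thm:knot}, with involution $\iota$ and Alexander polynomial $\Delta$. Let $E$ be an invariant exterior of $K$. Now $\Gamma$ denotes $\pi_1(E)$, and $\Lambda$ is the orbifold fundamental group of $E/\iota$. The two fixed points of $\iota$ give involutions $\alpha,\beta\in\Lambda\setminus\Gamma$. Since $\iota$ preserves the orientation of $K$ and reverses that of $S^3$, it acts as $-1$ on $H_1(E)=\Z$.

As $E$ is aspherical, $H^*(\Lambda,\h)$ is the $\iota$-invariant part of $H^*(E,\h)$. Suppose that $\rho(\alpha)$ and $\rho(\beta)$ are non-trivial, so that each has trace $-1$ on $\h$. By \eqref{eq:lef}, the Euler characteristic of $H^*(\Lambda,\h)$ is $\frac12(0-2)=-1$. Since $H^3(E,\h)=0$, this says that
\begin{equation}\label{eq:z1}
\dim Z^1(\Lambda,\h)=4+\dim H^2(\Lambda,\h).
\end{equation}

For $s\in\C\setminus\{0,\pm1\}$, define a dihedral representation $\rho_s:\Lambda\to H$. It factors through $H_1(E)\rtimes\langle\alpha\rangle$, sending a meridian $\mu$ to $z\mapsto sz$ and $\alpha$ to $z\mapsto1/z$. Both $\rho_s(\alpha)$ and $\rho_s(\beta)$ are non-trivial. As a $\Lambda$-module, $\h$ is the sum of the sign character of $\Lambda/\Gamma$ and the module induced from the character $\C_s$ of $\Gamma$. Hence at $\rho_s$ we have $H^0(\Lambda,\h)=0$ and
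\begin{equation}\label{eq:dihedral}
\dim Z^1(\Lambda,\h)=4+\dim H^1(\Gamma,\C_s).
\end{equation}
The last term is non-zero exactly when $\Delta(s)=0$. Fix a non-zero root $s_0$ of $\Delta$. Since $\Delta(1)$ and $\Delta(-1)$ are odd, $s_0\neq\pm1$.

The next lemma supplies the representation whose existence is assumed in \cite{CPY}. Bifurcation at roots of the Alexander polynomial is a familiar phenomenon; see \cite{HPS} for simple roots. We need no assumption on the multiplicity.

\begin{lemma}\label{lem:bif}
There are $\rho\in\Hom(\Lambda,H)$ arbitrarily close to $\rho_{s_0}$ such that $\rho(\Gamma)$ has no fixed point in $\C\mathrm P^1$.
\end{lemma}

\begin{proof}
Suppose that $\rho$ is close to $\rho_{s_0}$ and that $\rho(\Gamma)$ has a fixed point. The fixed set of $\rho(\Gamma)$ is invariant under $\rho(\alpha)$. It is contained in the pair of fixed points of $\rho(\mu)$, which are close to $0$ and $\infty$. Since $\rho(\alpha)$ is close to $z\mapsto1/z$, the group $\rho(\Gamma)$ fixes both points. Thus $\rho=g\rho_sg^{-1}$ with $(g,s)$ close to $(1,s_0)$. These representations form a four-dimensional complex manifold $D$.

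If the lemma fails, then near $\rho_{s_0}$ the scheme $\Hom(\Lambda,H)$ has underlying set $D$. By \eqref{eq:z1} and the bound on the number of relations, it is then a local complete intersection at $\rho_{s_0}$. So it is Cohen--Macaulay there and has no embedded components. By \eqref{eq:dihedral}, it is smooth at the dense set of points of $D$ where $\Delta(s)\neq0$. It is therefore reduced, and coincides with the manifold $D$. Its tangent space at $\rho_{s_0}$ then has dimension $4$, which contradicts \eqref{eq:dihedral}.
\end{proof}

The remaining step is a cohomological form of the non-orientable dimension estimate of \cite[Theorem 4.4]{CPY}.

\begin{proof}[Proof of Theorem \ref{thm:knot}]
Let $\Pi\subset\Lambda$ be the fundamental group of the Klein bottle $\partial E/\iota$. We have $H^*(\partial E,\C_{s_0})=0$, and the $(-1)$-eigenspace of $\iota$ on $H^1(\partial E,\C)$ is a line. So at $\rho_{s_0}$ we have $H^0(\Pi,\h)=0$ and $\dim Z^1(\Pi,\h)=4$. The restrictions to $\Pi$ of the representations in $D$ form a four-dimensional family. Hence the scheme $\Hom(\Pi,H)$ is smooth of dimension $4$ near $\rho_{s_0}|_\Pi$. At all nearby points $H^0(\Pi,\h)=0$ and $\dim H^1(\Pi,\h)=1$. The Klein bottle has Euler characteristic zero, so $\dim H^2(\Pi,\h)=1$ as well.

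Take $\rho$ as in Lemma \ref{lem:bif}, close to $\rho_{s_0}$. Then $H^0(\Gamma,\h)=0$, and duality gives $H^3(E,\partial E;\h)=0$. Thus $H^2(E,\h)\to H^2(\partial E,\h)$ is onto. Taking $\iota$-invariants, we see that $H^2(\Lambda,\h)\to H^2(\Pi,\h)$ is onto.

All obstruction classes for $\rho$ lie in the kernel of this map, since $\Hom(\Pi,H)$ is smooth at $\rho|_\Pi$. That kernel has dimension $\dim H^2(\Lambda,\h)-1$. By \eqref{eq:z1}, $\Hom(\Lambda,H)$ has dimension at least $5$ at $\rho$.

Representations near $\rho$ restrict to irreducible representations of $\Gamma$, which have finite centralizer. Restriction to $\Gamma$ is therefore finite-to-one on them. The restrictions lift to $\SL_2(\C)$, because $H^2(\Gamma,\Z/2)=0$. Irreducible representations with the same character are conjugate, and conjugacy classes have dimension $3$. So the character variety has a component of dimension at least $2$.

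Finally, $Th(p,q)$ is the closure of the braid $(\sigma_1\sigma_2^{-1}\cdots\sigma_{p-2}\sigma_{p-1}^{-1})^q$. This braid is homogeneous, so the knot is fibered \cite{St}, of genus $(p-1)(q-1)/2>0$. Hence $\Delta$ is non-trivial. As observed in \cite{CPY}, for odd $p$ and $q$ the knot is also the closure of a braid $bb^*$, where $b^*$ is the image of $b$ under a reflection of the disc. Place this closed braid in $S^3\subset\C^2$ with axis $\{w=0\}$. It is then invariant under $(z,w)\mapsto(\bar z,-w)$. This involution is conjugate to $x\mapsto-x$, and its two fixed points lie on the axis. So $Th(p,q)$ is strongly positive amphicheiral.
\end{proof}

\end{document}
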